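\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}[1]{\langle #1\rangle}

\begin{document}

\title[Robust transitivity of toral automorphisms]{Robust transitivity of nonhyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ergodic automorphism of a torus is $C^r$-robustly transitive for some finite $r$, whatever the dimension of its central subspace. More precisely, all nearby diffeomorphisms, volume preserving or not, are topologically mixing and have an ergodic invariant probability measure of full support.
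\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of $\T^N=\R^N/\Z^N$ is \emph{transitive} if it has a dense forward orbit, \emph{topologically mixing} if any two nonempty open sets $U,V$ satisfy $f^n(U)\cap V\ne\varnothing$ for all large $n$, and \emph{$C^r$-robustly transitive} if every diffeomorphism in some $C^r$-neighbourhood of $f$ is transitive. An automorphism $A_0\in\mathrm{GL}(N,\Z)$ of $\T^N$ is \emph{ergodic} if none of its eigenvalues is a root of unity, and \emph{hyperbolic} if none has absolute value $1$.

Our subject is the dynamics of small perturbations of an ergodic, nonhyperbolic automorphism $A_0$. There is an invariant splitting $\R^N=E^s\oplus E^c\oplus E^u$ corresponding to the eigenvalues of absolute value less than, equal to and greater than $1$, and the cosets of $E^c$ form the central foliation. The automorphism itself is Bernoulli, by a theorem of Y.~Katznelson \cite{Ka}. In the totally irreducible case E.~Lindenstrauss and K.~Schmidt \cite{LS} found that the central foliation puts strong constraints on its invariant sets and measures: proper closed invariant sets meet central leaves in compact sets, and invariant measures singular to Haar measure induce finite measures on these leaves. Such results depend on harmonic analysis. Since $A_0$ is not structurally stable, they say nothing about nearby maps.

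M.~Hirsch, C.~Pugh and M.~Shub \cite{HPS} asked whether ergodicity survives volume preserving perturbations. When $\dim E^c=2$ this was proved, in high regularity, by F.~Rodriguez Hertz \cite{RH} under an irreducibility hypothesis, and by F.~Argentieri and A.~Ulliana \cite{AU} without it.

If volume is not preserved, then even recurrence is in doubt, because the perturbation may contract the central direction in some places and expand it in others. The classical nonhyperbolic robustly transitive maps (see \cite{Ma,BD}, and \cite{CP} for recent work) owe their robustness to definite hyperbolicity along the centre on part of the space, of which $A_0$ has none. Indeed, Y.~Shi \cite{Shi} showed that partially hyperbolic automorphisms of Heisenberg nilmanifolds acquire proper attractors under $C^1$-small perturbations. The survey \cite{HHU} asks whether an affine diffeomorphism which is not Anosov can be robustly transitive. Recently M.~Tsujii and Z.~Zhang \cite{TZ} obtained $C^r$-robust transitivity, for large $r$, of the time-one maps of generic volume preserving Anosov flows in dimension three. There the centre is one-dimensional and $E^s\oplus E^u$ is not integrable, whereas for $A_0$ the centre has dimension at least two and $E^s\oplus E^u$ is integrable. As far as we know, no nonhyperbolic toral automorphism has been shown to be robustly transitive in any $C^r$ topology. We prove that all the ergodic ones are.

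\begin{theo}\label{t:main}
For every ergodic automorphism $A_0$ of $\T^N$ there exist an integer $r$ and a neighbourhood $\mathcal U$ of $A_0$ in $\mathrm{Diff}^r(\T^N)$ such that every $f\in\mathcal U$ has the following properties.
\begin{enumerate}
\item $f$ is topologically mixing;
\item $f$ has an ergodic invariant probability measure whose support is $\T^N$.
\end{enumerate}
\end{theo}

In particular, $f$ has no proper attractor, and each of its proper closed invariant sets is nowhere dense. We assume neither irreducibility nor semisimplicity, and $\dim E^c$ is arbitrary. The theorem applies, for instance, to the companion matrices of $u^4-u^3-u^2-u+1$ and $u^6-u^5-u^4-u^3-u^2-u+1$ considered in \cite{LS}, whose central subspaces have dimensions $2$ and $4$. It settles the question of \cite{HHU} for tori in the smooth category.

\begin{coro}\label{c:affine}
An affine diffeomorphism of $\T^N$ is $C^\infty$-robustly transitive if and only if its linear part is ergodic.
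\end{coro}

Our $r$ is large and depends on $A_0$. We do not decide what happens for $r=1$, and the measure in (2) is not claimed to be physical.

The proof rests on a principle of M.~Brin \cite{Br}: transitivity follows from recurrence if one can travel everywhere along stable and unstable leaves. Chain recurrence is not sufficient for this \cite{GS}, and we obtain true recurrence by constructing an invariant measure.

After some preparation in Section~\ref{s:prep}, we show in Section~\ref{s:dense} that any two points can be joined, up to an error $\eta$, by a bounded number of stable and unstable legs of length polynomial in $1/\eta$. The argument is homological and works in every central dimension; for related minimality statements with two-dimensional centre see \cite{RH,AU}. In Section~\ref{s:cohom} we deduce that a function of mean zero which is smooth along central leaves can be cancelled, to very high accuracy, by moving mass along stable and unstable leaves.

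This is the linear step of an iteration of Nash--Moser type, carried out in Section~\ref{s:iteration}. We add random stable and unstable jumps to the dynamics and make the stable jumps smaller and smaller, adjusting the laws of the jumps so that a positive density remains almost stationary. In Section~\ref{s:mixing} we pass to the limit and prove Theorem~\ref{t:main}.

\section{Perturbations and their central leaves}\label{s:prep}

For hyperbolic $A_0$ the theorem follows from structural stability, so we assume that $d=\dim E^c\ge1$. Put $E^h=E^s\oplus E^u$ and write points of $\R^N$ as $x=(y,z)$ with $y\in E^h$ and $z\in E^c$. Superscripts $s,u,c,h$ denote components, and $T_t$ is translation by $t$. We fix a Euclidean norm on $E^h$, with $E^s\perp E^u$, and numbers $\lambda_0<1$, $K\ge1$ such that
$$
\|A_0|_{E^s}\|\le\lambda_0,\qquad \|A_0^{-1}|_{E^u}\|\le\lambda_0,\qquad \|A_0^{\pm1}|_{E^h}\|\le\lambda_0^{-K},
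$$
and we set $\alpha=1/(4K)$.

Four parameters will be chosen, in this order: an integer $S\ge2$, a number $\eps>0$, an integer $q$, and a number $\delta>0$. Each is as large ($S$ and $q$) or as small ($\eps$ and $\delta$) as required in terms of $A_0$ and the earlier ones. We work with
$$
A=A_0^q,\qquad \lambda=\lambda_0^q,\qquad r=2S+3.
$$
We give $E^c$ a Euclidean norm, depending on $q$, for which $\|A^{\pm1}|_{E^c}\|\le3/2$, identify $E^c$ isometrically with $\R^d$, and declare it orthogonal to $E^h$. The closed ball of radius $R$ about $0$ in $E^c$ is $B^c(R)$, and $B^s,B^u$ are the closed unit balls of $E^s,E^u$.

The dependence of constants is important. The exponents $M,M_0,M_1,M_2$ depend only on $A_0$. The letter $C$ denotes constants depending only on $N$ and $S$; thus $C$ is smaller than any prescribed positive power of $1/\lambda$ once $q$ is large. Constants implied by $\ll$ may depend on $A_0,S,\eps,q$, and so may the thresholds in phrases like `for sufficiently large $L$'. None of these depends on $\delta$ or on the perturbation.

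From now on $D$ denotes differentiation in the central variable $z$ only. For $\omega\ge1$ we put
$$
\|X\|_k=\max_{0\le j\le k}\sup|D^jX|,\qquad \|X\|_{(\omega)}=\max_{0\le j\le S}\omega^{-j}\sup|D^jX|.
$$
Functions, and those central derivatives of them that we use, are understood to be jointly continuous in $x$ and in any parameters, until we reach Section~\ref{s:mixing}. By `interpolation' we mean the Landau--Kolmogorov inequality $\sup|D^jX|\le C(\sup|X|)^{1-j/k}(\sup|D^kX|)^{j/k}$ on $\R^d$.

\begin{defi}
A \emph{leaf map} is a homeomorphism $G(y,z)=(G^hy,G_yz)$ of $\R^N$, where $G^h$ is a volume preserving affine map and the $G_y$ are $C^{S+1}$ diffeomorphisms of $\R^d$. We write $\dn G$ for the supremum of the norms of the derivatives of orders $1,\dots,S+1$ of all the $G_y^{\pm1}$, and
$$
G_*X=(X\circ G^{-1})\,|\det DG^{-1}|
$$
for the action of $G$ on densities. The same notation is used for a single diffeomorphism of $\R^d$.
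\end{defi}

The chain rule gives
\begin{equation}\label{eq:chain}
\dn{G_1\cdots G_n}\le C^n\prod_i\dn{G_i}^{S+1},\qquad \|G_*X\|_{(\omega)}\le C\dn G^C\|X\|_{(\omega)}.
\end{equation}
The next statement is a weak form of the leaf conjugacy theorem of \cite{HPS}. We prove it in order to have the estimates.

\begin{prop}\label{p:model}
Every diffeomorphism $f$ of $\T^N$ which is sufficiently $C^r$-close to $A$ is a topological factor of a homeomorphism $F(x)=Ax+v(x)$, where $v\colon\T^N\to E^c$ satisfies
\begin{equation}\label{eq:v}
\|v\|_{S+2}\le\delta,\qquad \|v(y,\cdot)-v(y',\cdot)\|_{S+1}\le\delta|y-y'|^\alpha .
\end{equation}
\end{prop}

\begin{proof}
Write $f=A+p$ with $p$ periodic and $\|p\|_{C^r}\le\eta^2$, where $\eta\le\lambda$ is small. Let $[w]=\sup|w(y,z)-w(y',z)|/|y-y'|^{2\alpha}$, and let $\mathcal W$ be the set of maps $w\colon\T^N\to E^h$ with $\|w\|_r\le\eta$ and $[w]\le\eta$. For $w\in\mathcal W$ put $g=\id+w$, $v=p^c\circ g$ and $F=A+v$. Then $\|p\circ g\|_r+[p\circ g]\le C\eta^2$. Hence $F$ is a leaf map, the derivatives of $F_y^{\pm1}$ of orders $1,\dots,r$ are bounded by $C$, and $|F_y^{\pm1}z-F_{y'}^{\pm1}z|\le|y-y'|^{2\alpha}$.

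The equation $f\circ g=g\circ F$ is equivalent to
$$
w^s=(Aw^s+p^s\circ g)\circ F^{-1},\qquad w^u=A^{-1}(w^u\circ F-p^u\circ g).
$$
Let $\Phi(w)$ be the map defined by the right-hand sides. Since $\|A^{\pm1}|_{E^h}\|^{2\alpha}\le\lambda^{-1/2}$, we have $\|\Phi(w)\|_r\le C(\lambda\eta+\eta^2)$ and $[\Phi(w)]\le C\lambda^{-1/2}(\lambda\eta+\eta^2)$. So $\Phi$ preserves $\mathcal W$. A uniform change of size $\Delta$ in $w$ changes $p\circ g$ by at most $C\eta^2\Delta$, and changes $F^{\pm1}$ by at most $C\eta^2\Delta$ in the central direction only. Therefore $\Phi$ is Lipschitz for $\|\cdot\|_0$ with constant $C\lambda<1$.

The iterates $\Phi^n(0)$ converge uniformly, and by interpolation in $\|\cdot\|_{r-1}$, to a solution $w$. The corresponding $g$ is homotopic to the identity and hence onto. Interpolating $v(y,\cdot)-v(y',\cdot)$ between the orders $0$ and $2S+2$ gives \eqref{eq:v} for small $\eta$.
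\end{proof}

For the rest of the paper $F$ is a map as in Proposition~\ref{p:model}. We use the same symbols for maps of $\T^N$ and their lifts. The following maps $\phi_t$ parametrize the stable and unstable leaves of $F$.

\begin{lemm}\label{l:hol}
The limit $\phi_t=\lim F^{-n}T_{A^nt}F^n$ exists as $n\to+\infty$ if $t\in E^s$, and as $n\to-\infty$ if $t\in E^u$. It has the following properties.
\begin{enumerate}
\item The maps $\phi_t$ form continuous actions of $E^s$ and of $E^u$ by leaf maps commuting with $\Z^N$. Moreover $F\phi_t=\phi_{At}F$, and $\phi_t-T_t$ takes values in $E^c$.
\item If $|t|\le1$, then $\|\phi_t-T_t\|_{S+1}\le C\delta|t|^\alpha$.
\item If $|t|\le\lambda^{-j}$ with $j\ge0$, then $\dn{\phi_t}+\|\phi_t-T_t\|_0\le C^{j+1}$.
\item If $t,t'\in E^s\cup E^u$ and $|A^jt|,|A^jt'|\le\eta\le1$ for some $j\in\Z$, then
$$\|\phi_t\phi_{t'}\phi_{-t}\phi_{-t'}-\id\|_1\le C^{|j|+1}\eta^\alpha.$$
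\end{enumerate}
\end{lemm}

\begin{proof}
We treat $t\in E^s$; the other case is symmetric. By \eqref{eq:v}, $\|F^{-1}T_{At}F-T_t\|_{S+1}\le C\delta|t|^\alpha$ for $|t|\le1$, and this difference is central. The central derivatives of $F^{\pm n}$ of orders $1,\dots,S+2$ are at most $C^n$. So, as soon as $\lambda^n|t|\le1$, the terms of index $n$ and $n+1$ in our sequence differ by at most $C^{n+1}\delta(\lambda^n|t|)^\alpha$ in $\|\cdot\|_{S+1}$. Since $C\lambda^\alpha<1/2$, this proves convergence and (2). Assertion (1) follows from the formula for $\phi_t$.

For (3) use $\phi_t=F^{-j}\phi_{A^jt}F^j$, together with \eqref{eq:chain} and the inequality $\|\phi_t-T_t\|_0\le2\|\phi_{At}-T_{At}\|_0+1$. In (4), conjugation by $F^j$ gives the commutator of $\phi_{A^jt}$ and $\phi_{A^jt'}$. This preserves each central leaf and is within $C\eta^\alpha$ of the identity in $\|\cdot\|_1$, by (2). Conjugating back costs a factor $C^{|j|+1}$.
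\end{proof}

\begin{defi}
A \emph{path} with $k$ legs and of size at most $L$ is a composition $\gamma=\phi_{t_k}\cdots\phi_{t_1}$ with $t_i\in E^s\cup E^u$ and $|t_i|\le L$. If $\sum t_i=\mathbf n^h$ for some $\mathbf n\in\Z^N$, we call $T_{-\mathbf n}\gamma$ a \emph{loop}.
\end{defi}

A loop maps every central leaf of $\R^N$ to itself. All our paths will have at most $6N+8$ legs. Since $\log C/\log(1/\lambda)\to0$ as $q\to\infty$, Lemma~\ref{l:hol}(3) and \eqref{eq:chain} show that such a path of size at most $L$ satisfies
\begin{equation}\label{eq:eps}
\dn\gamma\le L^\eps,\qquad \|\gamma-T_{t_1+\dots+t_k}\|_0\le L^\eps
\end{equation}
for sufficiently large $L$. Estimates of this kind go back to \cite{RH}.

\section{Density of accessibility classes}\label{s:dense}

\begin{theo}\label{t:dense}
There is an exponent $M_1\ge1$ such that, for all sufficiently small $\eta>0$ and all $x,x'\in\T^N$, some path $\gamma$ with at most $3N+2$ legs and of size at most $\eta^{-M_1}$ satisfies $\gamma(x)\in x'+B^c(\eta)$.
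\end{theo}

We approximate the sets which can be reached from $x$ by cubical complexes and study the homology of their lifts to $\R^N$. Cycles can be pushed very far along $E^u$, and this will force the homology to be essentially finite. Valuations and finiteness of the homology of free abelian covers are classical topics (cf. \cite{BG,DF}). What we need here is an effective argument, and the bounds come from the following theorem of G.~Hermann \cite{Her}; see \cite[Section~3]{As} for a proof.

\begin{theo}[Hermann]\label{t:hermann}
Consider a system of $m$ linear equations over a polynomial ring in $l$ variables over a field, with coefficients and right-hand sides of degree at most $\Delta\ge1$. The solution module of the homogeneous system is generated by solutions of degree at most $(2m\Delta)^{2^l}$. If the inhomogeneous system is solvable, it has a solution satisfying the same bound.
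\end{theo}

Let $\mathcal R=\F_2[u_1^{\pm1},\dots,u_N^{\pm1}]$ be the group ring of $\Z^N$. The degree of an element of $\mathcal R$ is the largest $|\mathbf n|_1$ among its monomials $u^{\mathbf n}$. A system over $\mathcal R$ can be rewritten over $\F_2[u_1,u_1',\dots,u_N,u_N']$ by adding unknown multiples of the $u_iu_i'-1$ to each equation. Hence Theorem~\ref{t:hermann} holds over $\mathcal R$, with a bound polynomial in $m\Delta$ whose exponent depends only on $N$.

\begin{lemm}\label{l:liouville}
There is a number $\beta_0$, depending only on $A_0$, such that for every nonzero $\xi\in\Z^N$ some unit vector $t\in E^u$ satisfies $\xi\cdot t\gg|\xi|_1^{-\beta_0}$. Here $\xi\cdot t=\sum\xi_it_i$.
\end{lemm}

\begin{proof}
If $\xi$ annihilated $E^u$, its orbit under $A_0^\top$ would span a rational invariant subspace on which all eigenvalues have absolute value at most $1$. By Kronecker's theorem these would be roots of unity, contrary to ergodicity. Now $E^u$ has a basis of vectors with real algebraic coordinates. Apply Liouville's inequality to the product of $\xi$ with a basis vector which it does not annihilate.
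\end{proof}

Divide $\T^N$ into $Q^N$ standard cubes of side $1/Q$. A \emph{$Q$-set} is a nonempty union $Y$ of such closed cubes. Its preimage $\widetilde Y\subset\R^N$ is a cubical complex, whose cellular chain groups with coefficients in $\F_2$ are free $\mathcal R$-modules of rank at most $(2Q)^N$. As bases we take cells contained in $[0,1]^N$, so that the boundary matrices have degree at most $N$. All homology has coefficients in $\F_2$.

\begin{lemm}\label{l:finite}
There is an exponent $M_0\ge1$ with the following property for sufficiently large $Q$. Let $Y\subset Y'$ be $Q$-sets, and suppose that $\phi_t(Y)\subset Y'$ and $\|\phi_t-T_t\|_0\le Q$ for all $t\in E^u$ with $|t|\le Q^{M_0}$. Then the image of $H_k(\widetilde Y)\to H_k(\widetilde Y')$ is finite for every $k$.
\end{lemm}

\begin{proof}
In this proof $O(1)$ denotes exponents which depend only on $A_0$, and not on $M_0$. By Theorem~\ref{t:hermann}, the $k$-cycles of $\widetilde Y$ are generated by finitely many cycles of degree at most $Q^{O(1)}$. Let $c$ be one of them, and let $I\subset\mathcal R$ be the annihilator of its class $[c]\in H_k(\widetilde Y')$. We must show that $\mathcal R/I$ is finite. Suppose it is not.

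Applying Theorem~\ref{t:hermann} to the equation $pc=\partial w$, with unknowns $p\in\mathcal R$ and $w\in C_{k+1}(\widetilde Y')$, we see that $I$ is generated in degree at most $Q^{O(1)}$. Its zero set in $(\overline\F_2^{\,\times})^N$ has a component of positive dimension. By the B\'ezout inequality \cite{He}, each component of a subvariety of affine $N$-space defined by polynomials of degree at most $\Delta$ has degree at most $\Delta^N$. Clearing denominators and cutting with hyperplanes, we find an irreducible curve of degree at most $Q^{O(1)}$ on which $I$ vanishes and no $u_i$ vanishes identically.

Some $u_i$ is nonconstant on this curve, and so has a pole at a point of its smooth projective model. Let $\operatorname{ord}$ be the order of vanishing at that point, and put $\xi=(\operatorname{ord}u_1,\dots,\operatorname{ord}u_N)$. Each $|\xi_i|$ is at most the degree of the curve, so $0<|\xi|_1\le Q^{O(1)}$. Lemma~\ref{l:liouville} gives $t\in E^u$ with $|t|=Q^{M_0}$ and $\xi\cdot t\le-Q^{M_0-O(1)}$. If $\mathbf n\in\Z^N$ is a lattice point nearest to $t$, then
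\begin{equation}\label{eq:far}
\xi\cdot\mathbf n\le-Q^{M_0-O(1)}+Q^{O(1)}.
\end{equation}

The homotopy $\phi_{st}$, $0\le s\le1$, shows that $c$ is homologous in $\widetilde Y'$ to the singular cycle $\phi_t(c)$. The latter lies within distance $Q^{O(1)}$ of $\mathbf n$, and it is homologous to a cellular cycle in the subcomplex of $\widetilde Y'$ formed by the cubes which it meets. Consequently $[c]=u^{\mathbf n}[c']$ for a cycle $c'$ of $\widetilde Y'$ of degree at most $Q^{O(1)}$.

Thus the equation $pc'+\partial w=c$ has a solution with $p=u^{\mathbf n}$. But its coefficients and right-hand side have degree at most $Q^{O(1)}$, so it also has a solution with $\deg p\le Q^{O(1)}$. Then $u^{\mathbf n}-p$ annihilates $[c']$, hence also $[c]$, and therefore vanishes on our curve. It follows that
$$
\xi\cdot\mathbf n=\operatorname{ord}p\ge-|\xi|_1\deg p\ge-Q^{O(1)}.
$$
This contradicts \eqref{eq:far} if $M_0$ is large enough.
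\end{proof}

\begin{lemm}\label{l:fill}
Let $Y_0\subset\dots\subset Y_N$ be $Q$-sets such that the image $G_k$ of $H_k(\widetilde Y_k)\to H_k(\widetilde Y_{k+1})$ is finite for $0\le k<N$. Then $Y_N=\T^N$.
\end{lemm}

\begin{proof}
Let $\mathcal K_l$ be the cubical subdivision of $\R^N$ with vertex set $l\Z^N$. We claim that for each $k\le N$ there are an integer $l\ge1$ and an $l\Z^N$-equivariant chain map $\Psi$ from the chains of the $k$-skeleton of $\mathcal K_l$ to $C_*(\widetilde Y_k)$ which sends vertices to vertices. This is clear for $k=0$.

Given $\Psi$ for some $k<N$, choose a multiple $l'$ of $l$ such that $l'\Z^N$ acts trivially on the finite group $G_k$. By subdivision, $\Psi$ is defined on the $k$-skeleta of $\mathcal K_{l'}$ and $\mathcal K_{2l'}$. A $(k+1)$-cube $\Sigma$ of $\mathcal K_{2l'}$ is the sum of $2^{k+1}$ translates, by elements of $l'\Z^N$, of a cube $\Sigma'$ of $\mathcal K_{l'}$. So $[\Psi\partial\Sigma]=2^{k+1}[\Psi\partial\Sigma']=0$ in $G_k$. Choose a chain of $\widetilde Y_{k+1}$ bounded by $\Psi\partial\Sigma$ for one $\Sigma$ in each $2l'\Z^N$-orbit, and extend equivariantly. This proves the claim for $k+1$.

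For $k=N$ we obtain an augmentation preserving chain map
$$
C_*(\mathcal K_l)\longrightarrow C_*(\widetilde Y_N)\subset C_*(\mathcal K_{1/Q}).
$$
The outer complexes are free resolutions of $\F_2$ over the group ring of $l\Z^N$, so the composition induces an isomorphism on $H_N(\R^N/l\Z^N)=\F_2$. Hence $\widetilde Y_N/l\Z^N$ carries the fundamental cycle, which involves every $N$-cube.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
Put $Q=\lceil\eta^{-3/\alpha}\rceil$ and $L=Q^{M_0}$. Then $L\le\eta^{-M_1}$ with $M_1=4M_0/\alpha$, and we may assume that $L^\eps\le\eta^{-1}\le Q$. Let $Y_0$ be a cube containing $x$, and let $Y_{i+1}$ be the union of all cubes which meet $\phi_t(Y_i)$ for some $t\in E^u$ with $|t|\le L$. By \eqref{eq:eps} and Lemmas~\ref{l:finite} and \ref{l:fill}, $Y_N=\T^N$. So $x'$ can be reached from $x$ by $N$ unstable legs of size at most $L$, alternating with $N+1$ jumps inside cubes.

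By Lemma~\ref{l:hol}(2), each jump can be made by two short legs followed by a central translation of length $\ll Q^{-\alpha}\le\eta^3$. Omitting these translations leaves a path with $3N+2$ legs. By \eqref{eq:eps} its endpoint differs from $x'$ by a central vector of length $\ll L^\eps\eta^3\le\eta^2$.
\end{proof}

It will be important that polynomially many loops suffice for all central leaves at once.

\begin{coro}\label{c:loops}
There is an exponent $M_2$ with the following property. Let $1\le R\ll1$. For sufficiently large $\omega$ there is a set $\Gamma$ of at most $\omega^{M_2}$ loops, each with at most $3N+4$ legs and of size at most $\omega^{M_2}$, such that for all $y\in E^h$ and $z,z'\in B^c(R)$ some $\gamma\in\Gamma$ satisfies $|\gamma_y(z)-z'|\le\omega^{-4}$.
\end{coro}

\begin{proof}
Let $L=\omega^{5M_1}$. Theorem~\ref{t:dense}, applied to $(y,z)$ and $(y,z')$, gives a loop $\gamma=T_{-\mathbf n}\phi_{t_k}\cdots\phi_{t_1}$ of size at most $L$ with $|\gamma_y(z)-z'|\le\omega^{-5}$. By \eqref{eq:eps}, $|\mathbf n|\ll L$.

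Put $m=4/\alpha$ and $m'=(K+1)(m+1)$, and fix $L^{-m'}$-dense subsets of cardinality $\ll L^{N(m'+1)}$ in the balls of radius $L$ in $E^s$ and $E^u$. Replace each $t_i$ by a point $t_i+s_i$ of the appropriate subset, with $|s_i|\le L^{-m'}$. Then append the two legs $-\sum_{s_i\in E^s}s_i$ and $-\sum_{s_i\in E^u}s_i$. The result is a loop $\gamma'$ determined by $\mathbf n$ and the points $t_i+s_i$, so there are polynomially many possibilities for it.

Write $\phi_{t_i+s_i}=\phi_{s_i}\phi_{t_i}$. We can turn $\gamma'$ into $\gamma$ by a bounded number of interchanges of adjacent legs $s,t$ with $|s|\ll L^{-m'}$ and $|t|\le L$, after which the short legs cancel. For such a pair choose $j\in\Z$, with $|j|$ minimal subject to $\lambda^{|j|}\le L^{-m-1}$, and with sign such that $|A^jt|\le L^{-m}$. Then $|A^js|\ll L^{K(m+1)-m'}=L^{-m-1}$, and $C^{|j|+1}\le L$ because $q$ is large. By Lemma~\ref{l:hol}(4) and \eqref{eq:eps}, an interchange moves the endpoint by at most $L^{1+\eps-\alpha m}\le L^{-2}$. Hence $|\gamma'_y(z)-z'|\le\omega^{-4}$.
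\end{proof}

\section{A cohomological equation for densities}\label{s:cohom}

\begin{theo}\label{t:cohom}
There is an exponent $M\ge1$ such that the following holds for any given $P>0$, provided that $S$ is large enough in terms of $P$ and $\omega$ is sufficiently large. Let $e\colon\T^N\to\R$ satisfy $\int e=0$ and $\|e\|_{(\omega)}\le1$. Then there are finitely many $t_i\in E^s\cup E^u$ and $X_i\colon\T^N\to\R$ such that
$$
|t_i|\le\omega^M,\qquad\sum_i\|X_i\|_{(\omega^4)}\le\omega^M,\qquad
\Bigl\|e-\sum_i\bigl((\phi_{t_i})_*X_i-X_i\bigr)\Bigr\|_0\le\omega^{-P}.
$$
\end{theo}

The point is that $M$ does not depend on $P$. Most of the work takes place on a single central leaf. In the next two lemmas $1\le R\ll1$, $\omega$ is sufficiently large, and $\Gamma$ is a finite family of diffeomorphisms of $\R^d$ such that
\begin{equation}\label{eq:Gamma}
\dn\gamma\le\omega^\eps\ \text{ for all }\gamma\in\Gamma,\qquad
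\min_{\gamma\in\Gamma}|\gamma(z)-z'|\le\omega^{-4}\ \text{ for all }z,z'\in B^c(R).
\end{equation}
We write $\mathbf e_1,\dots,\mathbf e_d$ for the standard basis of $\R^d$.

\begin{lemm}\label{l:translations}
There is $\nu\in(0,1/4]$, depending only on $d$, such that the following holds with $\theta=\omega^{-\nu}$. There exist $p\in B^c(1/2)$, $\ell\in[\omega^{-3},\omega^{-2}]$ and $g_1,\dots,g_d\in\Gamma^{-1}\Gamma$ with
$$
|g_i(p)-p-\ell\mathbf e_i|\le\frac{\ell}{2d},\qquad\|Dg_i(p)-I\|\le\theta^2.
$$
\end{lemm}

\begin{proof}
Let $m=8d^2$ and $J=\lfloor\log\omega/\log m\rfloor$. Divide the cube $[0,\omega^{-2}]^d$ into $m^d$ equal subcubes, and continue for $J$ generations. For the centre $z$ of each cube of the last generation choose $\gamma^z\in\Gamma$ with $|\gamma^z(z)|\le\omega^{-4}$. Colour $z$ by the matrix $D\gamma^z(z)$, with its entries rounded to multiples of $\theta^3$. As $\eps<\nu/2$, there are at most $\theta^{-4d^2}$ colours.

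Suppose that no cube of generation less than $J$ has one colour occurring in all of its $m^d$ children. Then each colour is used at most $(m^d-1)^J$ times, whence $\omega^{4d^2\nu}\ge(1-m^{-d})^{-J}$. This is false for large $\omega$ if $\nu$ is small in terms of $d$.

So there is such a cube; let $\ell$ be its side. Taking points from corner children, we find $p,p_1,\dots,p_d$ of one colour with $|p_i-p-\ell\mathbf e_i|\le2\sqrt d\,\ell/m\le\ell/(4d)$. Put $g_i=(\gamma^{p_i})^{-1}\gamma^p$. By \eqref{eq:Gamma}, $|g_i(p)-p_i|\le2\omega^{\eps-4}$ and $\|Dg_i(p)-I\|\ll\omega^\eps\theta^3+\omega^{2\eps-4}$, and the lemma follows.
\end{proof}

\begin{lemm}\label{l:leaf}
Let $\psi\colon\R^d\to\R$ be supported in $B^c(R)$, with $\int\psi=0$ and $\|\psi\|_{(\omega)}\ll1$. If $S$ is large in terms of $P$, there are functions $X_\gamma$, $\gamma\in\Gamma\cup\Gamma^{-1}\Gamma$, such that $X_\gamma$ and $\gamma_*X_\gamma$ are supported in $B^c(R+1)$ and
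$$
\|X_\gamma\|_{(\omega^4)}\le\omega^{3d+2},\qquad\Bigl\|\psi-\sum_\gamma(\gamma_*X_\gamma-X_\gamma)\Bigr\|_0<\omega^{-P-1}.
$$
\end{lemm}

\begin{proof}
Take $p,\ell,\theta,g_i$ from Lemma~\ref{l:translations}. Put $s=\ell/\theta\in[\omega^{-3},\omega^{-1}]$, and introduce the coordinate $\zeta=(z-p)/s$. We write $|\cdot|_k$ for the $C^k$ norm in this coordinate.

We first move $\psi$ to a neighbourhood of $p$. A partition of unity splits $\psi$ into $\ll(\omega^\eps/s)^d$ pieces $\psi_j$, with supports of diameter at most $s\omega^{-\eps}/2$ and with $\|\psi_j\|_{(\omega^\eps/s)}\ll1$. Choose $\gamma_j\in\Gamma$ sending a point of the support of $\psi_j$ to within $\omega^{-4}$ of $p$. Then
$$
\psi^{(0)}=\sum_j(\gamma_j)_*\psi_j=\psi+\sum_j\bigl((\gamma_j)_*\psi_j-\psi_j\bigr)
$$
has integral zero and is supported in $\{|\zeta|\le1\}$. By \eqref{eq:chain}, both $|\psi^{(0)}|_S$ and $\sum_j\|\psi_j\|_{(\omega^4)}$ are $\ll\omega^{3d+C\eps}\le\omega^{3d+1}$.

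Next we use the $g_i$ as difference operators. Put $\mathbf v_i=(g_i(p)-p)/\ell$; these vectors form a matrix within $1/2$ of the identity. In the coordinate $\zeta$ the map $g_i$ sends $0$ to $\theta\mathbf v_i$, its derivative at $0$ is within $\theta^2$ of $I$, and its derivatives of orders $2,\dots,S+1$ are at most $s\omega^{C\eps}\le\theta^2$. So, on any ball of radius $\ll1$, the maps $g_i^{\pm1}$ differ from the translations by $\pm\theta\mathbf v_i$ by $\ll\theta^2$ in the $C^{S+1}$ norm. For $X$ supported in such a ball, Taylor's formula gives
\begin{equation}\label{eq:taylor}
|(g_i)_*X-X+\theta\,\partial_{\mathbf v_i}X|_k\ll\theta^2|X|_{k+2}\quad(k\le S-2),\qquad|(g_i)_*X|_S\ll|X|_S.
\end{equation}

Suppose that $\psi^{(j)}$ has integral zero and is supported in a $\zeta$-ball of radius $\ll1$. Then $\psi^{(j)}=\sum_i\partial_{\mathbf v_i}\Psi_i$, where the $\Psi_i$ are supported in a ball of radius $\ll1$ and $|\Psi_i|_k\ll|\psi^{(j)}|_k$ for all $k\le S$. This is the Poincar\'e lemma with compact supports: one integrates in each variable in turn, after subtracting a suitable multiple of a fixed bump function of that variable. Put
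$$
X_{ij}=-\Psi_i/\theta,\qquad\psi^{(j+1)}=\psi^{(j)}-\sum_i\bigl((g_i)_*X_{ij}-X_{ij}\bigr).
$$
Then $\psi^{(j+1)}$ has integral zero and support of radius $\ll1$, and \eqref{eq:taylor} gives $|\psi^{(j+1)}|_k\ll\theta|\psi^{(j)}|_{k+2}$ and $|\psi^{(j+1)}|_S\ll\theta^{-1}|\psi^{(j)}|_S$. For $j\le J=\lfloor S/2\rfloor$ we conclude that
$$
|\psi^{(j)}|_0\ll\theta^j\omega^{3d+1},\qquad|\psi^{(j)}|_S\ll\theta^{-j}\omega^{3d+1}.
$$
By interpolation $|X_{ij}|_k\ll\theta^{-k-1}\omega^{3d+1}$ for $k\le S$. In the coordinate $z$ this reads $\|X_{ij}\|_{(1/\ell)}\ll\theta^{-1}\omega^{3d+1}$.

Let $X_\gamma$ be the sum of the $-\psi_j$ with $\gamma_j=\gamma$ and of the $X_{ij}$, $j<J$, with $g_i=\gamma$. The remainder is $\psi^{(J)}$, and it is as small as required if $\nu J>P+3d+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cohom}]
Multiplying $e$ by a fixed smooth cutoff, we obtain a function $\tilde e$ on $\R^N$, supported in a ball of radius $\ll1$, whose $\Z^N$-periodization is $e$. Then $\int\tilde e=0$ and $\|\tilde e\|_{(\omega)}\ll1$.

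We first make the integral over each central leaf vanish. Fix a continuous probability density $\chi$ on $E^h$ with compact support. For $t\in E^h$ put $X_t(y,z)=\chi(y+t)\tilde e(y,z)$, and let
$$
e_1=\int(\phi_{t^s}\phi_{t^u})_*X_t\,dt=\tilde e+\int\bigl((\phi_{t^s}\phi_{t^u})_*X_t-X_t\bigr)\,dt.
$$
For every $y$ we have $\int e_1(y,z)\,dz=\chi(y)\iint\tilde e(y-t,z)\,dz\,dt=0$. Moreover $\|e_1\|_{(\omega)}\ll1$, and $e_1$ is supported in a ball of radius $R\ll1$. The last integral in the display runs over a bounded set of $t$. We replace it by a Riemann sum with uniform error less than $\omega^{-P-1}$; the weighted functions $X_t$ in this sum have total norm $\ll1$.

Let $\Gamma$ be given by Corollary~\ref{c:loops}. For large $q$ the bounds \eqref{eq:eps} also hold with $\eps/M_2$ in place of $\eps$. Then, for each $y$, the family $(\gamma_y)_{\gamma\in\Gamma}$ satisfies \eqref{eq:Gamma}, and Lemma~\ref{l:leaf} applied to $e_1(y,\cdot)$ provides functions $X^y_\gamma(z)$. By continuity, for all $y'$ near $y$,
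$$
\Bigl\|e_1(y',\cdot)-\sum_\gamma\bigl((\gamma_{y'})_*X_\gamma^y-X_\gamma^y\bigr)\Bigr\|_0<\omega^{-P-1},
$$
and all the functions involved are supported in $B^c(R+2)$. Choose finitely many continuous $\chi_i\ge0$, supported in such neighbourhoods, of radius at most $1$, of points $y_i$ with $|y_i|\le R$. We require that $\sum\chi_i\le1$, with equality for $|y|\le R$. Put $X_\gamma(y,z)=\sum_i\chi_i(y)X_\gamma^{y_i}(z)$. No derivatives in $y$ are taken, so $\|X_\gamma\|_{(\omega^4)}\le\omega^{3d+2}$. Since loops preserve $y$, the function $e_1-\sum_\gamma(\gamma_*X_\gamma-X_\gamma)$ is bounded by $\omega^{-P-1}$. It is supported in a ball of radius $\ll1$.

Finally we periodize. This commutes with the $(\phi_t)_*$ and removes the translations $T_{-\mathbf n}$ from the loops. For a path $\gamma=\phi_{t_k}\cdots\phi_{t_1}$ we have
$$
\gamma_*X-X=\sum_i\bigl((\phi_{t_i})_*X_i-X_i\bigr),\qquad X_i=(\phi_{t_{i-1}}\cdots\phi_{t_1})_*X.
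$$
In our situation $X_i$ has support of diameter $\ll\omega^\eps$, so its periodization has norm $\ll\omega^{C\eps}\|X\|_{(\omega^4)}$. As $\Gamma\cup\Gamma^{-1}\Gamma$ has at most $2\omega^{2M_2}$ elements, the theorem follows with $M=2M_2+3d+3$.
\end{proof}

\section{Almost stationary densities}\label{s:iteration}

In this section $a$ ranges over $B^s$ and $b$ over $B^u$, and $da$, $db$ are the normalized Lebesgue measures on these balls. We abbreviate $\phi_{A^na}$ to $\phi^{(n)}_a$. For families $U=(U_b)$ and $V=(V_a)$ of functions on $\T^N$ we put
$$
\mathcal D_n(U,V)=F_*\int(\phi_b)_*U_b\,db-\int(\phi_a^{(n)})_*V_a\,da.
$$

\begin{defi}
A \emph{triple} $(\rho,\sigma,\pi)$ consists of positive functions $\rho$, $\sigma_a$, $\pi_b$ on $\T^N$ with $\int\rho=1$ and $\int\sigma_a(x)\,da=\int\pi_b(x)\,db=1$ for every $x$. Its \emph{defect at level $n$} is $e=\mathcal D_n(\rho\pi,\rho\sigma)$.
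\end{defi}

Thus $x$ is drawn with density $\rho$, and $\sigma$, $\pi$ are the laws of a stable and an unstable jump from $x$. The defect is the difference between the densities of $F\phi_b(x)$ and $\phi^{(n)}_a(x)$. In particular $\int e=0$.

\begin{theo}\label{t:triples}
The parameters $S,\eps,q,\delta$ can be chosen so that, for infinitely many $n$, there is a triple with $|\sigma-1|,|\pi-1|\le1/2$ whose defect at level $n$ satisfies $\|e\|_0\le\lambda^{\alpha n}$.
\end{theo}

Call a positive function $X$ \emph{$\omega$-regular}, where $\omega\ge1$, if $|D^kX|\le\omega^kX$ everywhere for $1\le k\le S$. A triple is $\omega$-regular if $\rho$ and all the $\sigma_a,\pi_b$ are. Integrals of $\omega$-regular functions are $\omega$-regular. Products and quotients of two such functions are $C\omega$-regular, and so are their images under $F_*$ and under $(\phi_t)_*$ for $|t|\le1$.

Two lemmas are needed. The first raises the level by exchanging the order of the two jumps. It is an analogue of the Markov extension of a stationary measure on words of length $n$ to words of length $n+1$.

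\begin{lemm}\label{l:swap}
Let $(\rho,\sigma,\pi)$ be an $\omega$-regular triple with $\Lambda^{-1}\le\rho\le\Lambda$ and $|\sigma-1|,|\pi-1|\le\eta\le1/2$, and with defect $e$ at level $n$. Then there is a $C\omega$-regular triple $(\rho',\sigma',\pi')$ with $(C\Lambda)^{-1}\le\rho'\le C\Lambda$ and $|\sigma'-1|,|\pi'-1|\le\eta$, whose defect $e'$ at level $n+1$ satisfies
$$
\|e'\|_0\le C\|e\|_0+C^{n+1}\lambda^{\alpha\lfloor n/2\rfloor}\omega\Lambda.
$$
\end{lemm}

\begin{proof}
Put $W_{ab}=\rho\sigma_a\pi_b$, and define $\rho',\rho'',\pi',\sigma'$ by
\begin{align*}
\rho'&=\int(\phi_a^{(n)})_*(\rho\sigma_a)\,da,&\rho'\pi'_b&=\int(\phi_a^{(n)})_*W_{ab}\,da,\\
\rho''&=F_*\int(\phi_b)_*(\rho\pi_b)\,db,&\rho''\sigma'_a&=F_*\int(\phi_b)_*W_{ab}\,db.
\end{align*}
Then $(\rho',\sigma',\pi')$ is a triple, and $\rho''=\rho'+e$. Each value of $\pi'_b$ is a weighted average of values of $\pi_b$, and likewise for $\sigma'_a$, so the bound $\eta$ is preserved. The regularity and the bounds on $\rho'$ are immediate from the formulas.

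Since $\phi_a^{(n+1)}F=F\phi_a^{(n)}$ and $\rho'\sigma'_a=\rho''\sigma'_a-e\sigma'_a$,
$$
e'=\int(\phi_a^{(n+1)})_*(e\sigma_a')\,da+F_*\iint\bigl[(\phi_b\phi_a^{(n)})_*-(\phi_a^{(n)}\phi_b)_*\bigr]W_{ab}\,da\,db.
$$
The first term is at most $C\|e\|_0$. The integrand in the second is $\Theta_*Y-Y$, where $Y=(\phi_a^{(n)}\phi_b)_*W_{ab}$ and $\Theta=\phi_b\phi^{(n)}_a\phi_{-b}\phi^{(n)}_{-a}$. It is therefore at most $C\|\Theta^{-1}-\id\|_1\|Y\|_1$. Now use $\|Y\|_1\le C\omega\Lambda$ and Lemma~\ref{l:hol}(4) with $j=-\lfloor n/2\rfloor$.
\end{proof}

The second lemma shows that the terms in Theorem~\ref{t:cohom} can be produced by varying a triple.

\begin{lemm}\label{l:vary}
Let $n\ge1$, $\omega\ge1$, $X\colon\T^N\to\R$, and let $t\in E^s\cup E^u$ satisfy $|t|\le\lambda^{-n}/2$. Then there are families $U,V$ with $\int U_b\,db=\int V_a\,da$ such that
$$
\mathcal D_n(U,V)=(\phi_t)_*X-X,\qquad\|U_b\|_{(\omega)},\,\|V_a\|_{(\omega)}\le C^n\|X\|_{(\omega)}.
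$$
\end{lemm}

\begin{proof}
Say that a function has cost at most $c$ if it equals $\mathcal D_n(U,V)$ for families with $\int U_b\,db=\int V_a\,da$ and $\|U_b\|_{(\omega)},\|V_a\|_{(\omega)}\le c$. Cost is subadditive. Let $\chi^s,\chi^u\le C$ be continuous probability densities for $da$ and $db$, supported in $\frac12B^s$ and $\frac12B^u$.

For $t'\in\frac12B^u$ take $V=0$ and
$$
U_b=\chi^u(b-t')\,(\phi_{t'-b})_*X-\chi^u(b)\,(\phi_{-b})_*X.
$$
Then $\int U_b\,db=0$ by a change of variables, and $\mathcal D_n(U,0)=F_*((\phi_{t'})_*X-X)$. The same construction works on the stable side. Hence the functions
\begin{equation}\label{eq:basic}
F_*\bigl((\phi_b)_*X-X\bigr)\quad(b\in\tfrac12B^u),\qquad(\phi_a^{(n)})_*X-X\quad(a\in\tfrac12B^s)
\end{equation}
have cost at most $C\|X\|_{(\omega)}$, and so do their averages over $b$ and $a$. If $U_b=\chi^u(b)X$ and $V_a=\chi^s(a)X$, then $\mathcal D_n(U,V)$ differs from $F_*X-X$ by two such averages. So $F_*X-X$ has cost at most $C\|X\|_{(\omega)}$. By telescoping, $F_*^jY-Y$ has cost at most $C^{|j|}\|Y\|_{(\omega)}$ for every $Y$ and every $j\in\Z$.

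Now let $Y=(\phi_t)_*X-X$. Take $j=2n$ if $t\in E^s$, and $j=1-n$ if $t\in E^u$. Then $F^j_*Y$ is of one of the forms \eqref{eq:basic}, with $F_*^{2n}X$ or $F_*^{-n}X$ in place of $X$. Writing $Y=F_*^jY-(F_*^jY-Y)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:triples}]
Put $\kappa=\alpha/(200M)$ and $P=5\alpha/\kappa$. Choose $S\ge\alpha/\kappa$ so large that Theorem~\ref{t:cohom} holds for this $P$. This fixes $S$, and hence $r$, in terms of $A_0$. Choose $\eps$ and $q$ as required in the previous sections, with $q$ also so large that the finitely many constants $C$ below satisfy $C\le\lambda^{-\kappa}$.

Let $n_0$ be sufficiently large. For $n=13^in_0$, $i\ge0$, and $\tau=\lambda^n$ we construct a $\tau^{-\kappa}$-regular triple, with defect $e$ at level $n$, such that
\begin{equation}\label{eq:ind}
\tau^\kappa\le\rho\le\tau^{-\kappa},\qquad\|e\|_0\le\tau^\alpha,\qquad|\sigma-1|,|\pi-1|\le\tfrac12-2^{-i-1}.
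\end{equation}
For $i=0$ take $\rho=\sigma=\pi=1$. By \eqref{eq:v} and Lemma~\ref{l:hol}(2) the defect is at most $C\delta$. Since $n_0$ does not depend on $\delta$, we can choose $\delta$ so that \eqref{eq:ind} holds.

Suppose that we have such a triple at level $n$, and apply Lemma~\ref{l:swap} $12n$ times. We obtain a $\tau^{-2\kappa}$-regular triple, again written $(\rho,\sigma,\pi)$, with $\tau^{2\kappa}\le\rho\le\tau^{-2\kappa}$ and with the same bounds on $\sigma$ and $\pi$. Its defect $e$ at level $13n$ satisfies
$$
\|e\|_0\le C^n\bigl(\tau^\alpha+\lambda^{\alpha\lfloor n/2\rfloor}\tau^{-4\kappa}\bigr)\le2\tau^{2\alpha/5-5\kappa}\le\tau^{\alpha/3}.
$$
Put $\omega=\tau^{-3\kappa}$. Estimating the two terms of $e$ separately, and using $\kappa S\ge\alpha$, we get
$$
|D^Se|\le C\tau^{-2\kappa(S+1)}\le\tau^{\alpha/3}\omega^S.
$$
By interpolation, $\|e\|_{(\omega)}\le C\tau^{\alpha/3}$.

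Apply Theorem~\ref{t:cohom} to $-e/(C\tau^{\alpha/3})$. As $\omega^M\le\lambda^{-13n}/2$, we can apply Lemma~\ref{l:vary} at level $13n$ to each of the resulting terms. This yields families $U,V$ with $\int U_b\,db=\int V_a\,da$ such that
$$
\|e+\mathcal D_{13n}(U,V)\|_0\le\omega^{-P}=\tau^{15\alpha}
$$
and
$$
\|U_b\|_{(\omega^4)},\,\|V_a\|_{(\omega^4)}\le C^n\omega^M\tau^{\alpha/3}\le\tau^{\alpha/4}\min\rho.
$$
The last inequality holds because $(3M+3)\kappa\le\alpha/12$. Define a new triple by
$$
\tilde\rho=c\Bigl(\rho+\int U_b\,db\Bigr),\qquad\tilde\rho\tilde\pi_b=c(\rho\pi_b+U_b),\qquad\tilde\rho\tilde\sigma_a=c(\rho\sigma_a+V_a),
$$
where $c\in[1/2,2]$ makes $\int\tilde\rho=1$. It is $C\omega^4$-regular, and $C\omega^4\le\tau^{-13\kappa}$. We have $\tau^{13\kappa}\le\tilde\rho\le\tau^{-13\kappa}$, and the defect at level $13n$ is at most $2\tau^{15\alpha}\le\tau^{13\alpha}$. Finally $|\tilde\sigma-\sigma|$ and $|\tilde\pi-\pi|$ are at most $C\tau^{\alpha/4}\le2^{-i-2}$. This completes the induction.
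\end{proof}

\section{Invariant measures and topological mixing}\label{s:mixing}

We now derive Theorem~\ref{t:main} from Theorems~\ref{t:dense} and \ref{t:triples}, with the parameters fixed as in the latter. The first step is to turn the triples into an invariant measure which is spread out along both stable and unstable leaves.

\begin{prop}\label{p:measure}
There is an $F$-invariant Borel probability measure $\mu$ on $\T^N$ with the following properties.
\begin{enumerate}
\item $\mu$ is the law of $\phi_\beta(x)$, where $\beta=\sum_{j\ge0}A^{-j}b_j$, for some random variables $x\in\T^N$ and $b_j\in B^u$ such that the conditional law of $b_j$ given $x,b_0,\dots,b_{j-1}$ has density between $1/2$ and $3/2$.
\item The same holds, for other random variables, with $B^s$ and $A^j$ in place of $B^u$ and $A^{-j}$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a triple at level $n$ from Theorem~\ref{t:triples}, and let $\rho',\rho''$ be as in the proof of Lemma~\ref{l:swap}. We define a Markov chain, starting from a point $x_0$ with density $\rho$. Given $x_j$, draw $b_j$ with density $\pi_b(x_j)$. The point $F\phi_{b_j}(x_j)$ has density $\rho''$. By a maximal coupling, pass from it to a point $x'_{j+1}$ with density $\rho'$, which differs from it with probability at most $\lambda^{\alpha n}$. Then draw $(x_{j+1},a_{j+1})$ from the measure $\rho(x)\sigma_a(x)\,dx\,da$ conditioned on $\phi_a^{(n)}(x)=x'_{j+1}$.

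Every $x_j$ has density $\rho$. Given $x_j$ and all earlier variables, $b_j$ has density $\pi_b(x_j)$. The variables drawn after $(x_j,a_j)$ depend on this pair only through $x_j$. So, given $x_j$ and all later variables, $a_j$ has density $\sigma_a(x_j)$.

Put $w_j=F^{-j}x_j$. Outside an event of probability at most $n\lambda^{\alpha n}$ we have $F\phi_{b_j}(x_j)=\phi^{(n)}_{a_{j+1}}(x_{j+1})$ for all $0\le j<n$, that is,
\begin{equation}\label{eq:w}
\phi_{A^{-j}b_j}(w_j)=\phi_{A^{n-j-1}a_{j+1}}(w_{j+1}).
\end{equation}
By Lemma~\ref{l:hol}(2), $\operatorname{dist}(w_j,w_{j+1})\le C(\lambda^{\alpha j}+\lambda^{\alpha(n-j-1)})$. So, with $m=\lfloor n/2\rfloor$ and $k<m$, both $w_k$ and $w_{n-k}$ are within $C\lambda^{\alpha k}$ of $w_m$. For fixed $k$, \eqref{eq:w} and uniform continuity show that $w_k$ and $w_{n-k}$ differ from
$$
\phi_{\sum_{j<k}A^{-j}b_j}(w_0)\qquad\text{and}\qquad\phi_{\sum_{j<k}A^ja_{n-j}}(w_n),
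$$
respectively, by amounts which tend to zero as $n\to\infty$.

Pass to a subsequence along which the joint law of $w_m$, $w_0$, $w_n$, $(b_j)_{j\ge0}$ and $(a_{n-j})_{j\ge0}$ converges weakly, the finite sequences being extended by zeros. Call the limiting variables $w,x,\bar x,(b_j),(\bar a_j)$. Letting $k\to\infty$ in the estimates above gives, almost surely,
$$
w=\phi_{\sum A^{-j}b_j}(x)=\phi_{\sum A^j\bar a_j}(\bar x).
$$
The bounds on the conditional densities are inequalities between integrals of nonnegative continuous functions, so they persist in the limit. Let $\mu$ be the law of $w$. It is invariant, because $Fw_{m+1}=F^{-m}x_{m+1}$ has the same law as $w_m$, while $\operatorname{dist}(w_m,w_{m+1})\to0$ in probability.
\end{proof}

Let $\mathcal H^s\subset L^2(\mu)$ be the space of real functions which have a Borel representative invariant under all $\phi_t$, $t\in E^s$, and define $\mathcal H^u$ similarly. These subspaces are preserved by composition with $F^{\pm1}$. They are closed, as one sees by taking the upper limit of an almost everywhere convergent sequence of representatives.

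\begin{lemm}\label{l:support}
If $h\in\mathcal H^s\cap\mathcal H^u$ is nonnegative and nonzero, then the measure $h\mu$ has full support. In particular, $\mu$ has full support.
\end{lemm}

\begin{proof}
By Theorem~\ref{t:dense} it suffices to show that the support of $h\mu$ is invariant under every $\phi_t$. Let $t\in E^u$; the stable case is symmetric. Take a representative of $h$ which is invariant under the unstable action, and let $E=\{h>0\}$. We must show that $\mu(E\cap\phi_tO)>0$ for every open set $O$ with $\mu(E\cap O)>0$.

We use the notation of Proposition~\ref{p:measure}(1). For almost every $x$, the conditional law of $\beta$ given $x$ has support $\Omega=\sum_{j\ge0}A^{-j}B^u$. For every $k$ the point $F^k\phi_\beta(x)=\phi_{A^k\beta}(F^kx)$ has law $\mu$. As $b_0$ has bounded density, we can fix $k$ so large that, with positive probability,
$$
\phi_{A^k\beta}(F^kx)\in E\cap O\qquad\text{and}\qquad b_0+A^{-k}t\in B^u.
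$$
On this event $F^kx\in E$, and the open set $\{\beta'\in E^u:\phi_{A^k\beta'}(F^kx)\in\phi_tO\}$ meets $\Omega$, since it contains $\beta+A^{-k}t$. These last two conditions involve $x$ alone. Given almost any $x$ satisfying them, $\phi_{A^k\beta}(F^kx)$ lies in $E\cap\phi_tO$ with positive probability.
\end{proof}

The following form of the Hopf argument is due to Y.~Coud\`ene \cite{Co}. We include its short proof.

\begin{lemm}\label{l:hopf}
For every real $\psi\in L^2(\mu)$, all weak accumulation points of $\psi\circ F^n$ as $n\to+\infty$ lie in $\mathcal H^s\cap\mathcal H^u$.
\end{lemm}

\begin{proof}
Let $\psi\circ F^{n_i}\to h$ weakly, and suppose first that $\psi$ is continuous. By Mazur's lemma, $h$ is an almost everywhere limit of convex combinations of later and later terms of this sequence. Their upper limit is invariant under the stable action, because $\operatorname{dist}(F^nx,F^n\phi_tx)\to0$ for $t\in E^s$. So $h\in\mathcal H^s$. By approximation the same holds for all $\psi\in L^2(\mu)$.

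Symmetrically, accumulation points as $n\to-\infty$ lie in $\mathcal H^u$. If $\psi'\perp\mathcal H^u$, then those of $\psi'\circ F^{-n}$ are also orthogonal to $\mathcal H^u$, so $\psi'\circ F^{-n}\to0$ weakly. Hence $\int h\psi'\,d\mu=\lim\int\psi\cdot(\psi'\circ F^{-n_i})\,d\mu=0$, and $h\in\mathcal H^u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first prove both assertions for $F$. Let $U,V$ be nonempty open sets. Every weak accumulation point $h$ of $1_V\circ F^n$ is nonnegative, has integral $\mu(V)>0$, and lies in $\mathcal H^s\cap\mathcal H^u$. So $\int_Uh\,d\mu>0$ by Lemma~\ref{l:support}. By weak compactness,
$$
\liminf_{n\to\infty}\mu(U\cap F^{-n}V)>0,
$$
and $F$ is topologically mixing.

Let $E$ be the invariant set of points whose ergodic component gives measure zero to $U$. Then $\mu(E\cap U)=0$, and $1_E\in\mathcal H^s\cap\mathcal H^u$ by Lemma~\ref{l:hopf}. Lemma~\ref{l:support} forces $\mu(E)=0$. Letting $U$ run through a countable base, we see that almost every ergodic component of $\mu$ has full support.

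If $f$ is sufficiently $C^r$-close to $A_0$, then $f^q$ is a topological factor of such a map $F$, by Proposition~\ref{p:model}. Hence $f^q$ is topologically mixing and has an ergodic invariant probability measure $\mu'$ of full support. It follows that $f$ is topologically mixing, and $\frac1q\sum_{i=0}^{q-1}f^i_*\mu'$ is an ergodic $f$-invariant measure of full support.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:affine}]
If the linear part $A_0$ is ergodic, then the affine map has a fixed point and is conjugate to $A_0$ by a translation, so Theorem~\ref{t:main} applies. Otherwise some nontrivial character is invariant under a power $A_0^l$. An arbitrarily small change makes the translation part rational, and then a nontrivial power of this character is invariant under the $l$-th iterate of the affine map. That character takes finitely many values on each orbit, so no orbit is dense.
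\end{proof}

\end{document}
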